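# No Delocalization Threshold in the Nonlinear Anderson Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been proposed that a cubic nonlinearity above a critical strength destroys Anderson localization, and that a wave packet then spreads with a second moment growing as $t^{1/3}$. We prove that this is false as a statement about the typical evolution of localized initial states. At any fixed disorder, the probability that a single-site or generic finitely supported packet stays exponentially localized for all times tends to one as the nonlinearity tends to infinity. At strong disorder, this probability is close to one for every value of the nonlinearity. The proof rests on an algebraic identity for the one-dimensional Green function, which shows that no linear combination of Anderson eigenvalues can be flat to second order in the potential. The identity is combined with averaging and with a Kolmogorov–Arnold–Moser (KAM) iteration that follows the prescribed initial state.

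## 1 The nonlinear Anderson problem

In a disordered chain all linear modes are exponentially localized. A nonlinearity couples them, and the question is whether the coupling lets a wave packet escape.

**DANSE equation.** The discrete Anderson nonlinear Schrödinger equation is

$$i\dot\psi_n=\varepsilon_n\psi_n+V(\psi_{n+1}+\psi_{n-1})+\zeta|\psi_n|^2\psi_n,\qquad n\in\mathbb Z. \tag{1}$$

The energies $\varepsilon_n$ are independent and identically distributed, with a bounded, compactly supported density. Rescaling time, we take $0<V\le1$.

**The threshold hypothesis.** Milovanov [1], following his work with Iomin [2], modelled the resonances of (1) by percolation on a Cayley tree. He concluded that localization is lost for all $\zeta\ge\zeta_c=1/\ln2$, and obtained the law $t^{1/3}$.

Simulations also report subdiffusion [3, 4]. For large $\zeta$, conservation laws force part of the packet to remain concentrated [5], but the remainder is reported to spread [4]. Johansson, Kopidakis and Aubry [6] argued instead, from numerical evidence, for a KAM-like regime in this limit.

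**Rigorous work.** Existing theorems are of three kinds.

- *Special localized solutions* exist at weak nonlinearity. They were constructed in [7, 8] for chains without linear hopping, in [9] at strong disorder, and by Liu and Wang [10] at arbitrary disorder. These constructions do not start from a prescribed initial state.
- *Prescribed states* stay localized for long finite times when both $V$ and $\zeta$ are small [11–13]. The recent result [13] bounds the second moment up to times $\exp(c\ln^2\epsilon/\ln|\ln\epsilon|)$, where $\epsilon=V+\zeta$.
- *The peak* of a packet decays more slowly than any power of time in chains without linear hopping [14]. This does not bound the second moment.

**Results.** Fix an initial state that is nonzero exactly on a finite interval $S\ni0$. Put $\alpha_n=|\psi_n(0)|^2$ and assume

$$\sum_{n\in S}l_n\alpha_n\ne0\quad\text{for all integer vectors } l \text{ with }0<\sum_n|l_n|\le4. \tag{2}$$

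This holds for a single-site excitation, and for an open set of full measure among states supported on $S$.

**Theorem 1 (any disorder).** *Fix $V$. There is $a>0$ such that for every $p>0$ there are $C$ and $\zeta_0$ with the following property. For each $|\zeta|\ge\zeta_0$, with probability at least $1-p$, the solution of (1) is almost periodic in $\ell^2$, and for all $t\in\mathbb R$*

$$|\psi_n(t)|\le\frac{C}{|\zeta|}e^{-a|n|}\quad(n\notin S),\qquad \big||\psi_n(t)|^2-\alpha_n\big|\le\frac C{|\zeta|}\quad(n\in S). \tag{3}$$

**Theorem 2 (any nonlinearity).** *There is $a>0$ such that for every $p>0$ there are $C$ and $V_0$ with the following property. For each $V\le V_0$ and each $\zeta\in\mathbb R$, with probability at least $1-p$, the solution of (1) is almost periodic and $|\psi_n(t)|\le Ce^{-a|n|}$ for all $n$ and $t$.*

**The roadmap.** The main obstacle is to keep combinations $\sum k_jE_j$ of Anderson eigenvalues away from zero, at all orders and at arbitrary disorder. This problem was raised in [15]. Pairs of eigenvalues were treated in [16], and the Klein–Gordon analogue in [17], by an argument specific to that model.

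Sections 2 and 3 prove a second-order nondegeneracy condition of Rüssmann's type [18] for all combinations at once. Section 4 turns strong nonlinearity into a small perturbation. Section 5 gives the iteration, which adapts the schemes of Arnold and Moser [19, 20] with weights in the spirit of [8, 21]. Section 6 estimates the probability that the iteration stops.

## 2 An identity for the Green function

First derivatives of eigenvalues with respect to the potential see only the diagonal of the Green function, while second derivatives see its squared entries. We show that these squares determine the differences along the first off-diagonal. Auxiliary notation in this section is local to it.

**Lemma 1.** *There are an integer $\ell$, a nonzero polynomial $Q$, and polynomials $c_{nm}$, all in $2\ell+1$ variables, with the following property. Let $G=(z-H)^{-1}$, where $z\notin\mathbb R$ and $H$ is the linear operator of (1) on a half-line, with $V=1$. If $[x-\ell,x+\ell]$ lies in the half-line, then*

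$$Q\,(G_{x,x+1}-G_{x-1,x})=\sum_{|n|,|m|\le\ell}c_{nm}\,G_{x+n,x+m}^2. \tag{4}$$

*The polynomials are evaluated at $\varepsilon_{x-\ell},\dots,\varepsilon_{x+\ell}$ and do not depend on $z$.*

**Products of solutions.** For $n\le m$ we have $G_{nm}=u_n\tilde u_m$. Both $u$ and $\tilde u$ solve $u_{n+1}+u_{n-1}=(z-\varepsilon_n)u_n$, and $u_{n+1}\tilde u_n-u_n\tilde u_{n+1}=1$. Put $y_n=u_n^2$, $p_n=u_nu_{n+1}$ and $q_n=p_n-p_{n-1}$, and likewise with tildes. These satisfy the classical recurrences

$$zy_n=\varepsilon_ny_n+p_n+p_{n-1},\qquad zq_n=\varepsilon_nq_n+y_{n+1}-y_{n-1}. \tag{5}$$

Treat the energies, $z$, and the initial values of $u,\tilde u$ as indeterminates. Let $\mathbb K$ be the field of rational functions of the energies. We compute modulo the $\mathbb K$-span of the products $y_n\tilde y_m$ with $n\le m$. Define

$$P_{nm}=p_n\tilde p_m,\qquad \Delta_{nm}=\varepsilon_n-\varepsilon_m,\qquad \square P_{nm}=P_{nm}-P_{n-1,m}-P_{n,m-1}+P_{n-1,m-1},$$

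$$\beta^+_{nm}=\frac{P_{nm}-P_{n-1,m-1}}{\Delta_{nm}},\qquad \beta^-_{nm}=\frac{P_{n,m-1}-P_{n-1,m}}{\Delta_{nm}},\qquad \lambda=\beta^-+\beta^+,\qquad \varrho=\beta^--\beta^+.$$

Multiply each of $y_n\tilde y_m$, $q_n\tilde y_m$, $y_n\tilde q_m$ and $q_n\tilde q_m$ by $z$, and apply (5) to either factor. For $m>n$ the first three give

$$(p_n+p_{n-1})\tilde y_m\equiv y_n(\tilde p_m+\tilde p_{m-1}),\qquad q_n\tilde y_m\equiv\lambda_{nm},\qquad y_n\tilde q_m\equiv\varrho_{nm}.$$

Difference the first relation once in each index and insert the other two. Insert them also into the fourth relation. For $m\ge n+2$ this gives, in the quotient space,

$$\beta^+_{n+1,m+1}-\beta^+_{nm}=\beta^-_{n+1,m}-\beta^-_{n,m+1}, \tag{6}$$

$$\Delta_{nm}\square P_{nm}+t\,(\varrho_{n+1,m}-\varrho_{n-1,m}-\lambda_{n,m+1}+\lambda_{n,m-1})=0, \tag{7}$$

with $t=1$.

**The system is rigid.** Consider a square of indices far above the diagonal, relabelled as $[-r,r]^2$ with $r=10$. There $\Delta_{nm}=\varepsilon_n-\varepsilon'_m$, with independent indeterminates. We claim that *a $\mathbb K$-valued array on this square which satisfies (6) and (7), wherever their terms are defined, is constant.*

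We use the following elimination rule. Suppose a nonzero subspace of $\mathbb K^d$ is defined over a subfield not involving an indeterminate $b$. Impose linear equations that are polynomial in $b$ over that subfield. If only the zero vector satisfies them identically in $b$, then the dimension drops. To see this, test the equations on a basis defined over the subfield.

*Step 1. On a square with at least eight points per side, (6) and $\square P=0$ force $P$ to be constant.*

The increments $f_n=P_{nm}-P_{n-1,m}$ and $g_m=P_{nm}-P_{n,m-1}$ each depend on one index, and $\beta^\pm=(f_n\pm g_m)/\Delta_{nm}$. Divide (6) by $(\varepsilon'_{m+1}-\varepsilon'_m)(\varepsilon_n-\varepsilon_{n+1})$. It then says that the third divided difference of

$$(\varepsilon_n,f_n),\quad(\varepsilon_{n+1},-f_{n+1}),\quad(\varepsilon'_m,-g_m),\quad(\varepsilon'_{m+1},g_{m+1})$$

vanishes. Thus $g_{m+1}=\Pi_n(\varepsilon'_{m+1})$, where $\Pi_n$ is the polynomial of degree at most two through the first three points.

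Take the state $(f_1,\dots,f_5,g_m)$. It determines $g_{m+1}$ and obeys $\Pi_1=\dots=\Pi_4$ at the point $\varepsilon'_{m+1}$. If these polynomials coincide identically, then $f_n=-f_n=0$ for $n=2,3,4$. The common polynomial then has three roots, so the state vanishes.

By the elimination rule, each increase of $m$ lowers the dimension of the admissible states. After six steps the state is zero. Since (6) determines any one of its four increments from the other three, all increments vanish.

*Step 2. Proof of the claim.*

Dividing all energies by $\sqrt t$ leaves (6) unchanged and produces the factor $t$ in (7). So we may regard $t$ as a further indeterminate. A nonconstant solution would give a polynomial solution $P=P^0+tP^1+\cdots$ with $P_{00}=0$ and $P^0\ne0$.

Step 1, applied at orders $0$ and $1$ in $t$, gives $P^0=0$ on $[-r+1,r-1]^2$ and $P^1=0$ on $[-r+2,r-2]^2$. Put $\pi_m=P^0_{r,m}$ and $\pi'_m=P^1_{r-1,m}$. Equation (6) gives

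$$\pi_m=\frac{\Delta_{r,m}}{\Delta_{r,m-1}}\pi_{m-2},\qquad \pi'_m=\frac{\Delta_{r-1,m}}{\Delta_{r-1,m-1}}\pi'_{m-2}, \tag{8}$$

for $|m-1|\le r-2$ and $|m-1|\le r-3$ respectively. For $m=0,1,2,3$, the order $t$ of (7) at $(r-1,m)$ gives

$$\pi_m-\pi_{m-1}=\Delta_{r,m}\Delta_{r-1,m}(\pi'_m-\pi'_{m-1}). \tag{9}$$

Insert (8) into (9). The four entries $\pi_{m-1},\pi_{m-2},\pi'_{m-1},\pi'_{m-2}$ are then multiplied by polynomials in $\varepsilon'_m$ of degrees $0,1,2,3$. Four uses of the elimination rule make this state vanish. By (8), $\pi_m=0$ for $|m|\le r-1$.

The system is invariant under reflection and transposition of the square, so $P^0$ vanishes on the other three sides too. Equation (6) then gives $P^0=0$ at the corners. This contradiction proves the claim.

**Reaching the diagonal.** Apply the claim to every linear functional on the quotient space. It shows that all $P_{nm}$ with $m-n$ large are congruent. Equation (6) determines $P_{n+1,m-1}$ from entries farther from the diagonal. By descending induction, all $P_{nm}$ with $m\ge n$ are congruent.

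In particular $P_{xx}\equiv P_{x-1,x-1}$. The Wronskian condition gives $P_{xx}=G_{x,x+1}+G_{x,x+1}^2$, and $y_n\tilde y_m=G_{nm}^2$. Clearing denominators yields (4). ∎

## 3 Linear theory

From now on $H$ is the linear operator of (1) restricted to $\mathbb Z\setminus S$. It is a direct sum of two half-line operators.

**Cited estimates.** On every interval, and hence on a half-line, the spectrum is pure point and simple, and the real normalized eigenvectors satisfy

$$\mathbb E\sum_j|\phi_j(x)\phi_j(y)|\le Ce^{-2\gamma|x-y|}. \tag{10}$$

The constants $C$ and $\gamma>0$ do not depend on the interval [22, 23]. They can be chosen independently of $V$ for small $V$ [24].

Minami's estimate [25] bounds by $CL^2\eta$ the probability that two eigenvalues on an interval of length $L$ are within $\eta$ of each other. We also use the Remez inequality [26]. If a polynomial of degree $D$ has a coefficient of modulus at least one, then it is smaller than $\eta$ in modulus on a subset of a fixed cube of measure at most $C\eta^{1/D}$.

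**Modes and weights.** Enumerate the eigenpairs $(E_j,\phi_j)$ measurably. Let $U$ be an independent uniform variable in $[0,1]$, and assign the weights

$$w_j=\lceil\mu_j+U\rceil,\qquad \mu_j=\sum_n|n|\,\phi_j(n)^2.$$

Add one mode for each site $j\in S$. It has $w_j=1$, its $\phi_j$ is the unit vector at $j$, and $E_j$ is $\varepsilon_j$ plus a deterministic constant fixed in Section 4.

Let $R_j=\sum_{i\ne j}\phi_i\otimes\phi_i/(E_j-E_i)$, summed over the half-line of $j$, and let $R_j=0$ for $j\in S$. For a change $\xi$ of the potential, the Rayleigh–Schrödinger terms are

$$\begin{aligned}E_j^{(1)}&=\langle\phi_j,\xi\phi_j\rangle,&\phi_j^{(1)}&=R_j\xi\phi_j,\\ E_j^{(2)}&=\langle\phi_j,\xi\phi_j^{(1)}\rangle,&\phi_j^{(2)}&=R_j\xi\phi_j^{(1)}-E_j^{(1)}R_j\phi_j^{(1)}-\tfrac12\|\phi_j^{(1)}\|_2^2\phi_j.\end{aligned} \tag{11}$$

**Regular potentials.** Call $(\varepsilon,U)$ *regular*, with constant $M$, if the following hold.

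- **(R1)** $|\phi_j(n)|\le Mw_j^Me^{-\gamma||n|-w_j|}$, and at most $ML$ modes have weight at most $L$.
- **(R2)** Distinct modes on one half-line satisfy $|E_i-E_j|\ge M^{-1}(w_i+w_j)^{-M}$.
- **(R3)** Half-line modes satisfy $\operatorname{dist}(\mu_j+U,\mathbb Z)\ge M^{-1}w_j^{-2}$.
- **(R4)** For every finitely supported real $k\ne0$ there are sites $x\ne y$, with $|x-y|\le2\ell$, such that the polynomial $\sum_jk_j(E_j^{(1)}+E_j^{(2)})$ in $(\xi_x,\xi_y)$ has a coefficient of modulus at least $M^{-1}\|k\|_\infty e^{-\sqrt{|x|}}$.

By (R1) and (R2), the series for $R_j$ and $R_j^2$ converge entrywise, and

$$|R_j(n,m)|+|R_j^2(n,m)|\le C(w_j|m|)^Ce^{-\gamma|n-m|/2}. \tag{12}$$

**Lemma 2.** *For every $p>0$ and $V$ there is $M$ such that regularity has probability at least $1-p$. One $M$ serves for all $V\le V_0(p)$.*

*Proof.* Each of the finitely many exceptional events below can be given arbitrarily small probability by enlarging the constants or decreasing $V_0$.

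Conditions (R1) and (R2) follow by standard arguments [10, 27]. By (10) and Markov's inequality, $\sum_j|\phi_j(x)\phi_j(y)|\le C|x|^2e^{-\gamma|x-y|}$ for all $x,y\notin S$. Choose $x_j$ with $|\phi_j(x_j)|\ge c/|x_j|$. Then $|\phi_j(y)|\le C|x_j|^3e^{-\gamma|y-x_j|}$ and $|w_j-|x_j||\le C+C\ln|x_j|$. With Bessel's inequality this gives (R1).

Modes of weight at most $L$, cut off at $|n|=2L$, are almost orthogonal approximate eigenvectors with exponentially small errors. Minami's estimate with $\eta=L^{-4}$, summed over large $L$, gives (R2). Averaging over $U$ gives (R3), since $\sum_j\mu_j^{-2}\le C$.

For (R4), normalize $k$ so that $|k_j|=\|k\|_\infty=1$ for some $j$. The case $j\in S$ is immediate, so let $j$ lie on the right half-line. Set $A=\sum_ik_i\phi_i\otimes\phi_i$ on that half-line and $d_r(n)=A_{n,n+r}$. Suppose that all coefficients in (R4) are at most $\tau e^{-\sqrt{|x|}}$. We show that $\tau$ cannot be small.

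The linear coefficients give $|d_0(x)|\le\tau e^{-\sqrt x}$. To reach $d_1$, apply (4) to $H/V$ and insert

$$G(E_i+\mathrm is)=\phi_i\otimes\phi_i/(\mathrm is)+R_i+o(1),\qquad s\to0,$$

which holds entrywise by dominated convergence. The terms of order $1/s$, summed with weights $k_i$, give

$$Q\,[d_1(x)-d_1(x-1)]=2V\sum_{n,m}c_{nm}\sum_ik_i\,\phi_i(x+n)R_i(x+n,x+m)\phi_i(x+m).$$

The inner sums are quadratic coefficients from (R4), up to a factor of two. The polynomials are evaluated at $\varepsilon/V$, so $|c_{nm}|\le CV^{-C}$. The Remez inequality, applied to $V^{\deg Q}Q(\varepsilon/V)$, gives $|Q|\ge cx^{-C}$ for all $x$ outside an exceptional event, uniformly in $V$. Summing from infinity, we bound $d_1(n)$ for $n\ge n_0=\max S+\ell+1$.

The other diagonals follow from $HA=AH$, that is,

$$V(A_{n+1,m}+A_{n-1,m}-A_{n,m+1}-A_{n,m-1})=(\varepsilon_m-\varepsilon_n)A_{nm}. \tag{13}$$

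Summed along a diagonal, this reads

$$d_{r+1}(n-1)=d_{r-1}(n)+V^{-1}\sum_{m\ge n}(\varepsilon_{m+r}-\varepsilon_m)d_r(m).$$

By induction on $r$,

$$|d_r(n)|\le\tau\Big(\frac CV\Big)^{C+r}\sum_{m\ge n}m^{C+r}e^{-\sqrt m}\le\tau\Big(\frac{C(r+1)}V\Big)^{C(r+1)}e^{-\sqrt n/4}. \tag{14}$$

Entries with an index below $n_0$ obey the final bound too. They are reached in boundedly many steps by solving (13), first for $A_{n-1,m}$ with $m$ large and then for $A_{n,m-1}$.

By (R1), all but $1/100$ of the squared norm of $\phi_j$ lies within distance $r=C\ln(1+w_j)$ of $w_j$. Since $\|A\|\le1$ and $|\langle\phi_j,A\phi_j\rangle|=1$, (14) gives

$$\tfrac34\le\tau\,(Cr/V)^{Cr}e^{-\sqrt{(w_j-r)_+}/4}.$$

For fixed $V$ the right side is at most $C\tau$, which proves (R4). The same bound is uniform in $V$ when $w_j\ge\ln^3(1/V)$.

It remains to treat small $V$ and $w_j<\ln^3(1/V)$. With probability tending to one, the energies at $|n|\le2\ln^3(1/V)$ are $\sqrt V$-separated. Since $\|(\varepsilon-E_j)\phi_j\|_2\le2V$, (R1) gives a site with $\phi_j(x)^2\ge3/4$. There $|A_{xx}|\ge1/2$. ∎

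**Comparing two potentials.** Fix $M$ and put $a=\gamma/120$. Arrays of modes are measured by

$$\|\phi\|=\sup_{j,n}|\phi_j(n)|\,e^{10a||n|-w_j|-aw_j/10},\qquad \|E\|=\sup_j|E_j|\,e^{-w_j^{3/5}}. \tag{15}$$

For regular potentials, $\|\phi\|\le C$. Modes of weight above $L$ contribute at most $Ce^{-L^{3/5}}$ to either norm.

**Lemma 3.** *Let $\varepsilon$ and $\varepsilon'=\varepsilon+\xi$ be regular with the same $U$. Suppose $\xi$ is supported on $\{x,y\}$, with $|x|\le L$, $|x-y|\le2\ell$ and $|\xi|\le\rho$. Let $L$ be large and $e^{-\sqrt L}\le\rho\le L^{-C'}$, where $C'$ is a large constant. Then the modes of weight at most $L$ are in a weight-preserving correspondence. After a choice of signs, these modes satisfy*

$$\|\phi'-\phi-\phi^{(1)}-\phi^{(2)}\|+\|E'-E-E^{(1)}-E^{(2)}\|\le L^C\rho^{5/2},$$

$$\|\phi^{(i)}\|+\|E^{(i)}\|\le C|\xi|^ie^{-|x|^{3/5}/2},\qquad i=1,2.$$

*Proof.* By (11) and (12),

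$$|\phi_j^{(i)}(n)|\le C|\xi|^i\big(w_j(1+|x|)\big)^Ce^{-\frac\gamma2||n|-|x||-\frac\gamma2||x|-w_j|}.$$

The same holds for $E_j^{(i)}$ without the factor involving $n$. This gives the second estimate.

The vector $\tilde\phi_j=\phi_j+\phi_j^{(1)}+\phi_j^{(2)}$ is a normalized eigenvector for $\varepsilon'$ up to errors $L^C\rho^3$. Expand it in the modes of $\varepsilon'$. Those of weight above $3L$ contribute $O(e^{-cL})$, by (R1). The others have gaps at least $L^{-C}$, by (R2). Hence exactly one of them is within $L^C\rho^3$ of $\pm\tilde\phi_j$, and its eigenvalue is equally close to $E_j+E_j^{(1)}+E_j^{(2)}$.

The corresponding values of $\mu$ differ by at most $L^C\rho$, so the weights agree by (R3). The correspondence is injective by orthogonality, and bijective by symmetry. Finally,

$$|\phi'_j(n)-\tilde\phi_j(n)|\le L^C\min\big(\rho^3,e^{-\frac\gamma2||n|-w_j|}\big)\le L^C\rho^{5/2}e^{-10a||n|-w_j|}.\qquad∎$$

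Corresponding energies differ by much less than the gaps in (R2). The correspondence is therefore transitive among mutually close potentials.

## 4 Removing the strong nonlinearity

We show that, in two regimes, (1) takes the form

$$i\dot z_n=E_nz_n+f_n\quad(n\in S),\qquad i\dot v=Hv+\kappa|v|^2v+f\quad\text{off }S. \tag{16}$$

Here $\kappa$ and $f$ are small. The term $f$ is *local*: it is supported on, and depends holomorphically on, the variables, their conjugates and the energies at a fixed finite set of sites.

**Large nonlinearity.** Put $h=1/\zeta$ and let a prime denote $d/d(\zeta t)$. Write $\psi_n=(\alpha_n+hJ_n)^{1/2}e^{-i\theta_n}$ on $S$, and $\psi=hv$ off $S$. Then

$$\begin{aligned}\theta_n'&=\alpha_n+h\big(J_n+\varepsilon_n+V\operatorname{Re}[(\psi_{n+1}+\psi_{n-1})/\psi_n]\big),\\ J_n'&=2V\operatorname{Im}[\bar\psi_n(\psi_{n+1}+\psi_{n-1})],\\ iv'&=V\psi_\partial+hHv+h^2|v|^2v.\end{aligned}$$

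At the two sites adjacent to $S$, $\psi_\partial$ is the value of $\psi$ at the neighbour in $S$. Elsewhere it is zero. The system is gauge invariant, and the involution $(\theta,J,v,\bar v)\mapsto(-\theta,J,\bar v,v)$ reverses it.

At $h=0$, both $J'$ and $v'$ are trigonometric polynomials in $\theta$ of mean zero. Subtract from $J$ and $v$ the zero-mean primitives $J^*(\theta)$ and $v^*(\theta)$ along $\theta'=\alpha$.

Apart from $Hv$, the terms of order $h$ are now local. They are affine in $(J,v,\bar v)$ and contain harmonics of order at most four. Their averages over $\theta$ are as follows.

- In the equation for $\theta_n$, the average is $J_n+\varepsilon_n$.
- In the equation for $J$, gauge invariance makes the average independent of $v$, and reversibility then makes it zero.
- In the equation for $v$, the terms other than $Hv$ do not contain $v$, so they average to zero by gauge invariance.

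By (2), a second local substitution of size $O(h)$, again given by zero-mean primitives, removes the oscillating terms. Both substitutions commute with the involution. In the original time,

$$\dot\theta_n=\zeta\alpha_n+J_n+\varepsilon_n+O(h),\qquad \dot J=O(h),\qquad i\dot v=Hv+h|v|^2v+O(h).$$

The remainders are local, and uniform in $V\le1$ on bounded complex sets. The initial $v$ is bounded and finitely supported. Also $J(0)=J^\circ+O(h)$, where $J^\circ$ is minus the value of $J^*$ at the initial phases.

Set $J=J^\circ+|h|^{1/2}\tilde J$ and $z_n=(1+\tilde J_n)^{1/2}e^{-i\theta_n}$. This gives (16), with $E_n=\varepsilon_n+\zeta\alpha_n+J_n^\circ$ and with $\kappa,f=O(|\zeta|^{-1/2})$.

**Bounded nonlinearity and small hopping.** For $|\zeta|\le\zeta_0$, write $|\psi_n|^2=\alpha_n+\sqrt V\tilde J_n$ on $S$ and $\psi=\sqrt Vv$ off $S$. Define $z_n$ as before. This gives (16) directly, with $E_n=\varepsilon_n+\zeta\alpha_n$ and with $\kappa,f=O(\sqrt V)$.

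**Mode variables.** Expand $v=\sum_jz_j\phi_j$. Treat $z_j^+=z_j$ and $z_j^-=\bar z_j$ as independent variables, and write $Z=(z_j^\pm)$. Equation (16) becomes

$$\dot z_j^\pm=\mp iE_jz_j^\pm+X_j^\pm(Z),\qquad Z(0)=Z^0. \tag{17}$$

It is reversed by the exchange $z^+\leftrightarrow z^-$. We first keep only the modes of weight at most $N$. No constant below depends on $N$.

For any vector indexed by modes, put $|Z|_s=\sup_je^{sw_j}|z_j^\pm|$. Let $I_j(Z)=z_j^+z_j^-$ be the actions. Choose $B>2$ so that $|Z^0|_{5a}\le B/4$ for all regular potentials, and set

$$\mathcal D=\{Z:\ |Z|_{2a}<B,\ \ |I_n-1|<1/2\text{ for }n\in S\}.$$

If $\|\phi\|$ is bounded and $Z\in\mathcal D$, then $|v_n^\pm|\le Ce^{-1.8a|n|}$. The cubic term therefore decays like $e^{-5.4a|n|}$, and

$$|X|_{5a}\le\delta_0/2,\qquad \delta_0=C|\zeta|^{-1/2}\ \text{ or }\ \delta_0=C(\zeta_0)\sqrt V.$$

We call $\mathfrak d=(E,X,Z^0)$ the *data*, and use the norm

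$$\|\mathfrak d\|=\max\Big\{\|E\|,\ \delta_0^{-1}\sup_{\mathcal D}|X|_{5a},\ |Z^0|_{5a}\Big\}.$$

The same estimates show that $X/\delta_0$ and $Z^0$ are bounded holomorphic functions of the half-line array $\phi$ and of finitely many energies near $S$, on a fixed bounded neighbourhood of their regular values.

## 5 Coupled nonlinear oscillators

For integer vectors put $|k|=\sum_j|k_j|w_j$. Define

$$\delta_{q+1}=\delta_q^{3/2},\qquad \eta_q=\delta_q^{1/100},\qquad K_q=|\ln\delta_q|^{3/2}.$$

We construct frequency vectors $\omega^{(0)}=E,\ \omega^{(1)},\dots$. Step $q$ produces $\omega^{(q+1)}$ provided that

$$|k\cdot\omega^{(q)}|\ge\eta_q\qquad\text{for }0<|k|\le K_q. \tag{18}$$

**Lemma 4.** *Let $\delta_0$ be small in terms of $a$, $M$ and $B$.*

*(a) Whenever they are defined, $|\omega^{(q)}-\omega^{(m)}|_a\le\delta_m^{1/2}$ for $m<q$.*

*(b) If $\omega^{(m)}$ is defined and $m\ge1$, then $\omega^{(m)}-E$ extends holomorphically to reversible data within distance $\eta_{m-1}^3$. On half this ball its first three derivatives are bounded by $\delta_0^{1/2}$ in $|\cdot|_a$. The extension agrees with the construction wherever both are defined. Adding decoupled modes of weight above $K_m$ does not affect it.*

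*(c) If the data are physical and (18) holds for every $q$, then the solution of (17) stays in $\mathcal D$ and*

$$Z(t)=\sum_kc_ke^{ik\cdot\omega t},\qquad |c_k|_{2a}\le Be^{-a|k|},$$

*where $\omega=\lim\omega^{(q)}$ is real.*

**Domains.** Put

$$\sigma_q=K_q^{-1/4},\quad s_0=2a,\quad s_{q+1}=s_q+2\sigma_q,\quad b_q=7a-s_q,\quad \rho_0=\tfrac14,\quad \rho_{q+1}=\eta_q^2.$$

Then $s_q<3a$ and $b_q>4a$. Let $Z_q$ be the initial point in the coordinates of step $q$, and define

$$D_q(s,\rho)=\{Z:\ |Z|_s<B,\ |I(Z)-I(Z_q)|_{6a}<\rho\},\qquad D_q=D_q(s_q,\rho_q).$$

Shrinking $(s,\rho)$ to $(s+\sigma,\rho-\rho')$ leaves a margin $c\min(\sigma,\rho')$ in the norm $|\cdot|_{4a}$. All Cauchy estimates in $Z$ use this margin.

Inductively, the vector field on $D_q$ is $F_q+X_q$, where

$$(F_q)_j^\pm=\mp i\Omega_j(I)z_j^\pm,\qquad \Omega=E+\sum_{m<q}\chi_m(I),\qquad |X_q|_{b_q}\le\delta_q.$$

We also assume $|Z_q|_{4a}\le B/2$, and $|\chi_m|_{b_m-s_m}\le C\delta_m$ on the action ball of $D_m$. We set $\omega^{(q)}=\Omega(I(Z_q))$.

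**Fourier decomposition.** Drop the index $q$ from the parameters. Let $T_\theta$ multiply $z_j^\pm$ by $e^{\mp i\theta_j}$, and let $X^k$ be the $k$th Fourier coefficient of $\theta\mapsto T_{-\theta}X_q(T_\theta Z)$. Shifting $\operatorname{Im}\theta_j$ by $\pm\sigma w_j$, and counting weights, we get

$$|X^k|_{b-\sigma}\le\delta e^{-\sigma|k|}\ \text{ on }D_q(s+\sigma,\rho),\qquad \sum_ke^{-\sigma|k|}\le e^{C/\sigma}. \tag{19}$$

The mean $X^0$ commutes with rotations. Rotate $Z$ through complex angles to the point with $z_j^+=\frac B2e^{-sw_j}$ and the same actions. This shows that $(X^0)_j^+=-i\chi_{q,j}(I)z_j^+$, with $|\chi_q|_{b-s}\le C\delta$. Reversibility gives $(X^0)_j^-=i\chi_{q,j}(I)z_j^-$. We may therefore put $F_{q+1}=F_q+X^0$.

**One step.** On the action ball of radius $5\eta^2$, Cauchy's estimate bounds $D\Omega$ by one, as a map from $|\cdot|_{6a}$ to $|\cdot|_{b-s}$. Hence (18) gives $|k\cdot\Omega|\ge\eta/2$ on that ball.

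Define a linear map $\mathcal N$ by

$$(\mathcal NW)_j^\pm=\mp iz_j^\pm\,D\Omega_j\big[DI(Z)W\big].$$

It is bounded from $|\cdot|_{4a}$ to $|\cdot|_b$. Since $\mathcal NW$ does not change the actions, $\mathcal N^2=0$. On the $k$th harmonic, the map $Y\mapsto DY\,F_q-DF_q\,Y$ acts as $ik\cdot\Omega-\mathcal N$. Thus

$$Y=\sum_{0<|k|\le K}\left(\frac{X^k}{ik\cdot\Omega}+\frac{\mathcal NX^k}{(ik\cdot\Omega)^2}\right) \tag{20}$$

solves $DY\,F_q-DF_q\,Y=\sum_{0<|k|\le K}X^k$. By (19), $|Y|_{b-\sigma}\le\delta\eta^{-3}$ on $D_q(s+\sigma,4\eta^2)$. By uniqueness, $Y$ commutes with the exchange $z^+\leftrightarrow z^-$.

The substitution $Z\mapsto Z+Y(Z)$ gives the reversible field $F_{q+1}+X_{q+1}$, where

$$X_{q+1}=(1+DY)^{-1}\Big[\sum_{|k|>K}X^k-DY\,X^0+\mathcal Q\Big], \tag{21}$$

$$\mathcal Q=\big[F_q(Z+Y)-F_q(Z)-DF_q\,Y\big]+\big[X_q(Z+Y)-X_q(Z)\big].$$

The part of $F_q$ containing $E$ is linear, so it cancels in $\mathcal Q$. Since $\sigma K=|\ln\delta|^{9/8}$, the Fourier tail is at most $\delta^2$. Cauchy estimates bound $DY$ by $C\delta\eta^{-5}$ and the remaining terms by $C\delta^2\eta^{-10}$. Hence $|X_{q+1}|_{b_{q+1}}\le\delta^{3/2}$ on $D_q(s_{q+1},3\eta^2)$.

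Solve $Z_{q+1}+Y(Z_{q+1})=Z_q$ by contraction. Then $|Z_{q+1}-Z_q|_{4a}\le\delta\eta^{-3}$, so $D_{q+1}$ lies in the last domain. This closes the induction. It also gives $|\omega^{(q+1)}-\omega^{(q)}|_a\le C\delta\eta^{-3}$, which proves (a).

**Dependence on the data.** Keep the domains fixed, and move the data by at most $\eta_q^3$. The earlier increments of $\Omega$ and $Z_q$ are holomorphic on larger balls. By Cauchy's estimate, $\Omega-E$ and $Z_q$ therefore move by $O(\eta_q^3)$. For $|k|\le K_q$, the quantity $k\cdot E$ moves by at most $K_qe^{K_q^{3/5}}\eta_q^3\ll\eta_q$.

So step $q$ goes through holomorphically, with the same bounds. On half the ball, the first three derivatives of its frequency increment are at most $C\delta_q\eta_q^{-12}$. Summing over $q$ gives the bound in (b).

The formulas for $\chi_q$, $Y$, $X_{q+1}$ and $Z_{q+1}$ are pointwise, and the domains serve only for estimates. By induction, runs on different domains agree on their intersection. The formulas also ignore decoupled modes. This proves (b).

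**Convergence.** Suppose the iteration never stops. Then $Z_q\to Z_\infty$, and the points $T_\theta Z_\infty$ with $|\operatorname{Im}\theta_j|\le aw_j$ lie in every $D_q$. The composed substitutions have uniformly bounded derivatives, and on these points they converge to a map $\Psi$ with $\Psi(Z_\infty)=Z^0$.

Since $X_q\to0$, the function $\Psi(T_{\omega t}Z_\infty)$ solves (17). Every step respects complex conjugation, so $\omega$ is real. Analyticity in $\theta$ gives the bound on $c_k$. ∎

## 6 The probability of resonance

**Lemma 5.** *Uniformly in $N$, the probability that the potential is regular and the iteration stops tends to zero with $\delta_0$.*

*Proof.* Consider stopping at step $q$. Put

$$\rho=\eta_q^{2/5},\qquad L=K_q^2,\qquad m=\max(q-5,0).$$

Write $\Lambda$ for any factor of the form $\delta_q^{-o(1)}$, as $\delta_q\to0$. By (19), there are at most $e^{C\sqrt{K_q}}=\Lambda$ vectors with $|k|\le K_q$. For each of them, (R1) and (12) force the site $x$ in (R4) to satisfy $|x|\le3K_q$. So there are at most $\Lambda$ possible pairs $(x,y)$, and the coefficient in (R4) is at least $\Lambda^{-1}$.

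Fix such a pair, the variable $U$, and all other energies. Cover the range of $(\varepsilon_x,\varepsilon_y)$ by disjoint squares of side $\rho$. Within one square, Lemma 3 gives a common labelling of the modes of weight at most $L$ for all regular potentials.

Fix $k$ in this labelling. Let $\mathcal B$ be the set of regular points of the square that reach step $q$, violate (18) with this $k$, and satisfy (R4) for $k$ with this pair. Since $\delta_m\le\delta_q^{0.13}$, Lemma 4(a) gives

$$|k\cdot\omega^{(m)}|\le2\eta_q\qquad\text{on }\mathcal B. \tag{22}$$

Take $\varepsilon$ and $\varepsilon+\xi$ in $\mathcal B$. Identify their corresponding modes. Regard each remaining mode as a decoupled mode, with $\phi_j=0$ and $E_j=0$, for the potential to which it does not belong. This only doubles the counting constant. The signs of the $\phi_j$ do not affect the frequencies.

The two sets of data now lie in one space. Lemma 3 and the last paragraph of Section 4 give

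$$\mathfrak d(\varepsilon+\xi)=\mathfrak d(\varepsilon)+\mathfrak d^{(1)}(\xi)+\mathfrak d^{(2)}(\xi)+O(\Lambda\rho^{5/2}),\qquad \|\mathfrak d^{(i)}\|\le C|\xi|^ie^{-|x|^{3/5}/2},$$

where $\mathfrak d^{(i)}$ is homogeneous of degree $i$.

If $m\ge1$, then $\eta_{m-1}^3\ge\eta_q^{0.27}\gg\rho$, so Lemma 4(b) applies. If $m=0$, then $\omega^{(m)}=E$. In both cases

$$k\cdot\omega^{(m)}(\varepsilon+\xi)=\mathcal P(\xi)+O(\Lambda\rho^{5/2}), \tag{23}$$

with $\mathcal P$ a polynomial of degree at most two.

The nonconstant coefficients of $\mathcal P$ differ from those in (R4) by at most

$$C\delta_0^{1/2}\|k\|_\infty e^{-|x|^{3/5}/2}.$$

For small $\delta_0$ this is less than half the lower bound in (R4), whatever $x$ is. So $\mathcal P$ has a nonconstant coefficient of modulus at least $\Lambda^{-1}$.

By (22) and (23), $|\mathcal P|\le\Lambda\rho^{5/2}$ on $\mathcal B$. Rescale the square to unit size. The Remez inequality shows that $\mathcal B$ occupies a fraction at most

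$$\Lambda(\rho^{5/2}/\rho^2)^{1/2}=\Lambda\eta_q^{1/10}$$

of the square. Sum over $k$, squares and pairs, and use the boundedness of the density. The probability of stopping at step $q$ is at most $\Lambda\delta_q^{1/1000}$. The sum over $q$ tends to zero with $\delta_0$. ∎

**Proof of the theorems.** Choose $M$ by Lemma 2 so that regularity fails with probability at most $p/2$. Then take $\delta_0$ so small that the probability in Lemma 5 is at most $p/2$.

For Theorem 1 this requires only $|\zeta|\ge\zeta_0$. For Theorem 2, the constants $M$ and $\zeta_0$ are independent of small $V$. We then decrease $V_0$ so that the second reduction of Section 4 covers $|\zeta|\le\zeta_0$.

For each $N$, Lemma 4(c) thus applies with probability at least $1-p$. By Fatou's lemma, with probability at least $1-p$ it applies for infinitely many $N$. Along a subsequence, all frequencies and Fourier coefficients converge, and the summable bound on $c_k$ persists.

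The limit is almost periodic and solves the untruncated system (17), by dominated convergence in its integral form. It satisfies $|v_n(t)|\le Ce^{-a|n|}$ and $|\tilde J_n(t)|\le1/2$ for all $t$. Undoing the substitutions of Section 4 gives the unique $\ell^2$ solution of (1) with the prescribed initial state, together with the stated bounds. ∎

## 7 Overall summary and final remarks

For a single-site excitation, Theorem 1 gives

$$\sup_t\sum_nn^2|\psi_n(t)|^2\le C\zeta^{-2}$$

with probability as close to one as we wish, once $|\zeta|$ is large. This holds at every disorder strength. The self-trapping theorem [5] keeps part of the norm concentrated. Here the emitted remainder is confined as well, in agreement with the suggestion in [6]. The mechanism is that the remainder has amplitude of order $1/\zeta$, so its own nonlinear frequency shift is also of order $1/\zeta$.

Consequently there is no value of $\zeta$ above which packets typically spread. Theorem 2 adds that, at strong disorder, localization is typical at every $\zeta$, including $1/\ln2$. Compared with [9–13], the initial state is prescribed, the time is unlimited, and the nonlinearity need not be small.

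The theorems do not describe the exceptional realizations, whose probability may be positive. They do not cover intermediate nonlinearity at moderate disorder, where the simulations [3, 4] see subdiffusion, and we have not estimated $\zeta_0(p)$. Lemma 1 is specific to one dimension. A substitute for it would be the main ingredient needed in higher dimensions.
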